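\documentclass[12pt]{amsart}
\usepackage{amssymb}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\F{\mathbb F}
\def\1{\mathbf 1}
\def\d{\,\mathrm d}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem{question}{Question}

\begin{document}

\title{Chowla's cosine problem in abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a sum of $n$ cosines with distinct positive integer frequencies
takes a value at most $-cn^{1/4}$; the best earlier exponent was $1/5$. We also
settle the corresponding structural problem in arbitrary abelian groups. If the
Fourier transform of a finite symmetric set $A$ is bounded below by $-K$, and if
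$|A|/K^4$ is large, then the indicator of $A$ is close to a sum of at most
$(1+o(1))K$ indicators of finite subgroups. The threshold $K^4$ is optimal up to
a constant factor. The proofs use a Markov chain built from the spectral measure
of a positive-definite sequence.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper is about the algebraic structure which a positive-definite sequence
must have when, away from the origin, it takes only the values $0$ and $1$.

Let $B$ be a set of $n$ positive integers. The function
$\sum_{b\in B}\cos2\pi bt$ has mean zero, so it takes negative values.
\emph{Chowla's cosine problem}, which goes back to a question of Ankeny and
Chowla (\cite{Ch1}), asks how negative its minimum has to be. Chowla conjectured
in \cite{Ch2} that the minimum is always at most $-c\sqrt n$, which would be best
possible.\footnote{Take the positive differences of a set $S$ whose nonzero
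differences are all distinct. The cosine sum is then at least $-|S|/2$. See
\cite{Bu} for recent work on the constant.}

That the minimum tends to $-\infty$ follows from Cohen's work on Littlewood's
conjecture (\cite{Co}). After Roth (\cite{Ro}) and Bourgain (\cite{Bo}), Ruzsa
obtained in \cite{Ru} the bound $-\exp(c\sqrt{\log n})$. Polynomial bounds were
found in 2025 by Jin, Milojevi\'c, Tomon and Zhang (\cite{JMTZ}) and,
independently, by Bedert (\cite{Be}). Bedert's method gives the exponent
$1/5-o(1)$, and Shankar (\cite{Sh}) has removed the $o(1)$. To our knowledge,
$-cn^{1/5}$ is the best bound proved so far. We improve the exponent.

\begin{theorem}\label{cosine}
For every finite nonempty set $B$ of positive integers,
$$
\min_{t\in\R}\ \sum_{b\in B}\cos2\pi bt\ \leq\ -10^{-6}\,|B|^{1/4}.
$$
\end{theorem}

The problem makes sense in any discrete abelian group $G$. We write $\widehat G$
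for the dual group, $\langle x,\theta\rangle$ for the value of the character
$\theta$ at $x$, and $\widehat f(\theta)=\sum_xf(x)\langle x,\theta\rangle$.

\begin{definition*}
A finite nonempty set $A\subset G\setminus\{0\}$ with $A=-A$ is
\emph{$K$-positive} if $\widehat{\1_A}\geq-K$ on $\widehat G$.
\end{definition*}

In a group with torsion, such a set can be large while $K$ stays bounded. For
example, if $H_1,\ldots,H_k$ are nontrivial finite subgroups, any two of which
meet only in $0$, then $\bigcup H_i\setminus\{0\}$ is $k$-positive. The cosine
problem thus becomes the following question: how large must $|A|$ be, in terms of
$K$, for $A$ to be essentially a union of subgroups?

Sanders studied this question in \cite{Sa}. He proved that $A$ is close to a
union of few subgroups when $K$ is at most a small power of $\log|A|$. He could
allow a small power of $|A|$ when $A$ occupies a positive proportion of a finite
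group. In that dense case, a theorem on graphs in \cite{JMTZ} allows every
exponent below $1/4$. Our main result needs no density assumption and reaches the
exact threshold.

\begin{theorem}\label{structure}
There is an absolute constant $C$ with the following property. Let $A$ be a
$K$-positive set in an abelian group $G$, and put $\eta=(K^4/|A|)^{1/18}$. Then
there are finite subgroups $H_1,\ldots,H_k$ of $G$, with $0\leq k\leq(1+C\eta)K$,
such that
\begin{equation}\label{close}
\sum_{x\in G}\Big(\1_A(x)-\sum_{i=1}^k\1_{H_i}(x)\Big)^2\leq C\eta\,|A|.
\end{equation}
In particular $\big|A\,\triangle\,\bigcup_iH_i\big|\leq C\eta\,|A|$.
\end{theorem}

The following facts complete the picture.
\begin{itemize}
\item The example above shows that the bound on $k$ is asymptotically sharp.
\item The threshold $K^4$ is sharp. For arbitrarily large $K$ there are
$K$-positive sets with $|A|\geq K^4$ for which the left side of (\ref{close}) is
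at least $|A|/2$, even if $K^2/60$ subgroups are allowed (see the Appendix).
\item The exponent $1/4$ of Theorem \ref{cosine} holds in every torsion-free
abelian group, and in $\Z/\ell\Z$ with $\ell$ prime for sets of density less than
$9/10$ (Corollary \ref{subgroup}).
\end{itemize}
We do not prove Chowla's conjectured exponent $1/2$ for the integers. By the
second fact, that exponent cannot be reached by lowering the threshold in
Theorem \ref{structure}.

\medbreak
Our point of view has a parallel in the study of van der Corput sets by Bergelson and
Lesigne (\cite{BL}), which builds on the work of Kamae and Mend\`es France
(\cite{KMF}). There, a nonnegative trigonometric polynomial with prescribed
spectrum is read as a positive-definite sequence, and questions on such sequences
are transferred to their spectral measures. Multiplying sequences, that is,
convolving measures, then yields closure properties (\cite{BL}, Subsections 1.2.3
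and 1.4.2). We convolve the spectral measure of $\1_A+K\1_{\{0\}}$ with itself.
Since $\1_A^2=\1_A$, this changes the measure only by a multiple of Haar measure.
Products of positive-definite objects also play a central part in \cite{Be} and
\cite{JMTZ}. The new step here is to turn the convolution identity into a Markov
chain on $\widehat G$ and to find the subgroups in $\widehat G$.

In Section \ref{chain-sec} we construct this chain and show that two steps are
almost the same as one. In Section \ref{idem-sec} we prove, for any reversible
chain with this property, that consecutive states have almost the same transition
probabilities. In Section \ref{Z-sec} we deduce that our transition probabilities
are close to Haar measures of open subgroups. Theorem \ref{cosine} follows,
because the circle is connected. Section \ref{struct-sec} contains the proof of
Theorem \ref{structure}, some corollaries and some questions. The proofs use only
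elementary probability and basic Fourier analysis on compact abelian groups.

\medbreak
The group $\widehat G$ is written additively, and its Haar measure
$\mathrm d\theta$ has total mass $1$. We identify an absolutely continuous
measure on $\widehat G$ with its density, and $\|\cdot\|$ is the norm of
$L^1(\mathrm d\theta)$. We put $\tau_\alpha\mu(\xi)=\mu(\xi-\alpha)$. All
constants implied by $O(\cdot)$ are absolute.

\section{Positive-definite sequences of 0's and 1's}\label{chain-sec}

In Sections \ref{chain-sec}, \ref{Z-sec} and \ref{struct-sec}, $A$ is a
$K$-positive set and
$$
n:=|A|,\qquad \epsilon:=K^4/n.
$$
Every character of a subgroup extends to the whole group, so we may assume that
$A$ generates $G$. Then $G$ has only finitely many finite subgroups $H$. Their
annihilators $V=H^\perp$ are the open subgroups of $\widehat G$. Such a $V$ has
measure $1/|H|$, and its Haar probability measure has density
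$\lambda_V:=|H|\,\1_V$.

\subsection{The spectral measure and its convolution square}

The sequence $p:=\1_A+K\1_{\{0\}}$ is positive-definite. Its spectral measure has
the even, continuous density
$$
P:=\widehat p=K+\widehat{\1_A}\geq0,\qquad\int P=K.
$$
The Fourier coefficients of $P$ are bounded by $\int P$, so $K\geq1$. Since
$p^2=\1_A+K^2\1_{\{0\}}$, we have
\begin{equation}\label{square}
R:=P*P=P+K^2-K\geq P.
\end{equation}
Parseval's identity gives
\begin{equation}\label{moments}
T:=\int PR=\sum_xp(x)^3=n+K^3,\qquad \int R^2=\sum_xp(x)^4=n+K^4.
\end{equation}

\subsection{The associated Markov chain}

Let $\Omega:=\{P>0\}$. For $\theta\in\Omega$ we define two probability densities
on $\widehat G$, both vanishing outside $\Omega$:
$$
\pi(\alpha):=\frac{P(\alpha)R(\alpha)}T,\qquad
\mu_\theta(\alpha):=\frac{P(\alpha)P(\theta-\alpha)}{R(\theta)}.
$$
Let $(X_0,X_1,X_2)$ be the Markov chain on $\Omega$ with initial law $\pi$ and
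transition probabilities $\mu_\theta$. The density of $\mu_\theta$ with respect
to $\pi$ is
\begin{equation}\label{kernel}
q(\theta,\alpha)=\frac{T\,P(\theta-\alpha)}{R(\theta)R(\alpha)}.
\end{equation}
This function is symmetric, so the chain is reversible and each $X_i$ has law
$\pi$.

\begin{proposition}\label{two-steps}
The pairs $(X_0,X_1)$, $(X_1,X_0)$ and $(X_0,X_0-X_1)$ have the same law.
Moreover, for every measurable $\varphi:\Omega^2\to[0,1]$,
\begin{equation}\label{idem}
\big|\E\,\varphi(X_0,X_2)-\E\,\varphi(X_0,X_1)\big|\leq\epsilon.
\end{equation}
\end{proposition}

\begin{proof}
The pair $(X_0,X_1)$ has density
$$
\nu_1(\theta,\alpha)=\frac1TP(\theta)P(\alpha)P(\theta-\alpha).
$$
Since $P$ is even, the first assertion follows. By (\ref{square}) we have
$\nu_1\leq\nu$, where
$$
\nu(\theta,\alpha):=\frac1TP(\theta)P(\alpha)R(\theta-\alpha).
$$
The pair $(X_0,X_2)$ has density
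$$
\nu_2(\theta,\alpha)=\frac{P(\theta)P(\alpha)}T
\int_\Omega\frac{P(\xi)}{R(\xi)}\,P(\theta-\xi)P(\xi-\alpha)\d\xi ,
$$
and $P\leq R$ shows that $\nu_2\leq\nu$ as well. By (\ref{moments}), the total
mass of $\nu$ is $(n+K^4)/(n+K^3)\leq1+\epsilon$. Hence both $\int\varphi\,\nu_1$
and $\int\varphi\,\nu_2$ lie between $\int\varphi\,\nu-\epsilon$ and
$\int\varphi\,\nu$.
\end{proof}

\section{Almost idempotent Markov chains}\label{idem-sec}

A reversible chain on a finite set for which two steps are exactly the same as
one step has a simple form. The state space splits into classes, and all the
states in a class have the same transition probabilities. We need an approximate
version of this fact, with constants independent of the state
space.\footnote{Almost idempotent channels are studied by Kitaev in \cite{Ki},
under a uniform hypothesis in operator norm. Our hypothesis holds only on
average, and we do not use his results.}

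\subsection{The statement}

In this section $(\Omega,\pi)$ is any probability space, and
$q:\Omega^2\to[0,+\infty)$ is a symmetric measurable function with
$\int q(x,y)\d\pi(y)=1$ for all $x$. The triple $(X_0,X_1,X_2)$ has density
$q(x_0,x_1)q(x_1,x_2)$ with respect to $\pi^{\otimes3}$.

\begin{theorem}\label{markov}
Let $\epsilon>0$, and suppose that (\ref{idem}) holds for every measurable
$\varphi:\Omega^2\to[0,1]$. Then
$$
\E\int\big|q(X_0,y)-q(X_1,y)\big|\d\pi(y)\leq54\,\epsilon^{1/6}.
$$
\end{theorem}

If we could apply (\ref{idem}) to $\log q$, we would obtain a bound on a relative
entropy, and the theorem would follow. But $\log q$ is unbounded. The two lemmas
below confine $q(X_0,X_1)$ to a window on which the logarithm varies by a
controlled amount.

We may assume that $\epsilon<1$, and we put
$$
\delta:=\epsilon^{1/3},\qquad L:=\delta^{-2},\qquad q_{ij}:=q(X_i,X_j).
$$
Almost surely $q_{01}$ and $q_{12}$ are positive. We have
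$$
\E\,\frac{q_{02}}{q_{01}}\leq\int q(x_0,x_2)q(x_1,x_2)\d\pi^{\otimes3}=1.
$$
The law of the triple is unchanged when $X_0$ and $X_2$ are exchanged, so
\begin{equation}\label{ratios}
\E\,\frac{q_{02}}{q_{01}}\leq1\qquad\text{and}\qquad
\E\,\frac{q_{02}}{q_{12}}\leq1.
\end{equation}
If $I$ is a compact interval in $(0,+\infty)$, we write $[t]_I$ for the point of
$I$ nearest to $t$. For $s\geq0$ and $t>0$ we have
\begin{equation}\label{clip}
[s]_I/[t]_I\leq\max(1,s/t).
\end{equation}

\subsection{Two lemmas}

\begin{lemma}\label{drop}
For every measurable $b:\Omega\to(0,+\infty)$,
$$
\P\big(q_{01}\geq b(X_0)\ \text{and}\ q_{12}\leq e^{-2L}b(X_0)\big)\leq3\delta^2.
$$
\end{lemma}

\begin{proof}
Let $I(x):=[e^{-L}b(x),b(x)]$, and define
$$
\varphi(x,y):=\frac1L\log\frac{[q(x,y)]_{I(x)}}{e^{-L}b(x)}\in[0,1],\qquad
\Delta:=\varphi(X_0,X_2)-\varphi(X_0,X_1).
$$
By (\ref{clip}), the positive part of $\Delta$ is at most $q_{02}/(Lq_{01})$. Its
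expectation is therefore at most $1/L$. By (\ref{idem}), $\E\Delta\geq-\epsilon$.
So the negative part of $\Delta$ has expectation at most $\epsilon+1/L$. Now
$\Delta=-1$ whenever $q_{01}\geq b(X_0)$ and $q_{02}\leq e^{-L}b(X_0)$, and this
event thus has probability at most $\epsilon+1/L$.

The event in the lemma is contained in the union of this event and the event
$q_{02}>e^Lq_{12}$. By (\ref{ratios}), the latter has probability at most
$e^{-L}\leq1/L$. Finally, $\epsilon+2/L\leq3\delta^2$.
\end{proof}

\begin{lemma}\label{window}
There is a measurable $a:\Omega\to(0,+\infty)$ such that
$$
\P\big(a(X_0)\leq q_{01}\leq e^{4L}a(X_0)\big)\geq1-8\delta.
$$
\end{lemma}

\begin{proof}
Let $F_x(t)$ be the integral of $q(x,\cdot)$ over the set
$\{y:q(x,y)\leq t\}$. This is a distribution function, and $F_x(t)\leq t$ for
$t\geq0$. So $a(x):=\min\{t:F_x(t)\geq\delta\}$ is a measurable function with
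values in $[\delta,+\infty)$. It satisfies
$$
\P\big(q_{01}<a(X_0)\big)\leq\delta\qquad\text{and}\qquad
\P\big(q_{12}\leq a(X_1)\mid X_0,X_1\big)\geq\delta.
$$
The second inequality and Lemma \ref{drop} give, for every measurable $b>0$,
\begin{equation}\label{quantile}
\P\big(q_{01}\geq b(X_0)\ \text{and}\ a(X_1)\leq e^{-2L}b(X_0)\big)\leq3\delta.
\end{equation}
Taking $b=a$, we obtain $\P\big(a(X_1)\leq e^{-2L}a(X_0)\big)\leq4\delta$. Since
$(X_0,X_1)$ and $(X_1,X_0)$ have the same law, it follows that
$$
\P\big(a(X_1)\geq e^{2L}a(X_0)\big)\leq4\delta.
$$
Combining this with (\ref{quantile}) for $b=e^{4L}a$, we get
$\P\big(q_{01}\geq e^{4L}a(X_0)\big)\leq7\delta$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{markov}]
Let $I:=[a(X_0),e^{4L}a(X_0)]$, and let $E$ be the event that both $q_{01}$ and
$q_{02}$ belong to $I$. By Lemma \ref{window} and (\ref{idem}),
$$
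\P(E^c)\leq8\delta+(8\delta+\epsilon)\leq17\delta.
$$
Put $r:=[q_{02}]_I/[q_{01}]_I$. On $E$ we have $r=q_{02}/q_{01}$. On $E^c$ we
have $r\leq1+q_{02}/q_{01}$, by (\ref{clip}). Hence (\ref{ratios}) gives
$\E\,r\leq1+17\delta$.

On the other hand, we can apply (\ref{idem}) to the logarithm of $q$ truncated to
the window, after rescaling it to $[0,1]$ as in Lemma \ref{drop}. This gives
$\E\log r\geq-4L\epsilon=-4\delta$. Since $\log r\leq2(\sqrt r-1)$, we obtain
$$
\E(\sqrt r-1)^2\leq\E(r-1-\log r)\leq21\delta.
$$
Using $(1-r)_+\leq2|\sqrt r-1|$, we deduce that
$$
\E\Big(1-\frac{q_{02}}{q_{01}}\Big)_+\leq2\sqrt{21\delta}+17\delta\leq27\sqrt\delta.
$$
Exchanging $X_0$ and $X_2$, we see that the left side equals
$$
\E\Big(1-\frac{q_{02}}{q_{12}}\Big)_+
=\E\int\big(q(X_1,y)-q(X_0,y)\big)_+\d\pi(y).
$$
This is half of the quantity to be estimated, because $q(X_0,\cdot)$ and
$q(X_1,\cdot)$ both have integral $1$.
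\end{proof}

\section{Open subgroups and the cosine problem in $\Z$}\label{Z-sec}

We return to the chain of Section \ref{chain-sec}. By (\ref{kernel}),
Proposition \ref{two-steps} and Theorem \ref{markov},
\begin{equation}\label{rows}
\E\,\|\mu_{X_0}-\mu_{X_1}\|\leq54\,\epsilon^{1/6}.
\end{equation}

\subsection{Almost invariant densities}

An idempotent probability measure on a compact group is the Haar measure of a
subgroup (\cite{KI}). Approximate statements of this kind are classical (see for
example \cite{Fo}). We include a proof of the version that we need.

\begin{lemma}\label{haar}
Let $\mu$ be a probability density on $\widehat G$, and let
$$
s:=\int\|\mu-\tau_\alpha\mu\|\,\mu(\alpha)\d\alpha.
$$
There is an open subgroup $V$ of $\widehat G$ such that
$\|\mu-\lambda_V\|\leq16s$.
\end{lemma}

\begin{proof}
If $s>1/8$, any $V$ will do, so we assume that $s\leq1/8$. The function
$\omega(\alpha):=\|\mu-\tau_\alpha\mu\|$ is continuous, even and subadditive. We
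integrate the inequality $\omega(\alpha)\leq\omega(\xi)+\omega(\xi-\alpha)$ in
$\xi$ against $\min(\mu,\tau_\alpha\mu)$, which has total mass
$1-\omega(\alpha)/2$. This gives
$$
\omega(\alpha)\big(2-\omega(\alpha)\big)\leq4s\leq1/2.
$$
So $\omega$ takes no value in $[1/2,3/2]$. It follows that
$V:=\{\omega<1\}=\{\omega<1/2\}$ is an open subgroup, and that $\omega\leq4s$ on
$V$. Consequently $\|\mu-\mu*\lambda_V\|\leq4s$.

Since $\omega\geq1$ outside $V$, we have $\mu(V^c)\leq s$. On $V$ the density
$\mu*\lambda_V$ equals $\mu(V)\lambda_V$, so
$\|\mu*\lambda_V-\lambda_V\|=2\mu(V^c)\leq2s$.
\end{proof}

\subsection{The transition probabilities}

For $\theta\in\Omega$, let $V_\theta$ be an open subgroup minimizing
$\|\mu_\theta-\lambda_V\|$, and let $\rho(\theta)$ be the minimum. There are
finitely many open subgroups. We break ties by a fixed ordering, so that
$\theta\mapsto V_\theta$ is measurable.

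\begin{proposition}\label{near-haar}
We have $\E\,\rho(X_0)\leq1728\,\epsilon^{1/6}$.
\end{proposition}

\begin{proof}
Suppose that $\theta$ and $\theta-\alpha$ belong to $\Omega$. From the definition
of $\mu$ we get, for all $\xi$,
$$
\mu_\theta(\xi)=\mu_\theta(\theta-\xi)\qquad\text{and}\qquad
\tau_\alpha\mu_{\theta-\alpha}(\xi)=\mu_{\theta-\alpha}(\theta-\xi).
$$
Hence $\|\mu_\theta-\tau_\alpha\mu_{\theta-\alpha}\|
=\|\mu_\theta-\mu_{\theta-\alpha}\|$, and the triangle inequality gives
$$
\|\mu_\theta-\tau_\alpha\mu_\theta\|\leq2\,\|\mu_\theta-\mu_{\theta-\alpha}\|.
$$
We take $(\theta,\alpha)=(X_0,X_1)$. Since $(X_0,X_0-X_1)$ has the law of
$(X_0,X_1)$, inequality (\ref{rows}) yields
$$
\int\Big(\int\|\mu_\theta-\tau_\alpha\mu_\theta\|\,\mu_\theta(\alpha)\d\alpha\Big)
\pi(\theta)\d\theta\leq108\,\epsilon^{1/6}.
$$
It remains to apply Lemma \ref{haar} to each $\mu_\theta$.
\end{proof}

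\subsection{The case of the integers}

\begin{proof}[Proof of Theorem \ref{cosine}]
Let $-K/2$ be the minimum of the cosine sum. The set $A:=B\cup(-B)$ is
$K$-positive, and $n=2|B|$. It generates a group isomorphic to $\Z$, whose dual
has no proper open subgroup. So $\rho(\theta)=\|\mu_\theta-1\|$. Since $X_1$ has
law $\pi$, we have $\pi=\E\,\mu_{X_0}$, and Proposition \ref{near-haar} gives
$$
\|\pi-1\|\leq1728\,\epsilon^{1/6}.
$$
The set $\{P\leq2K\}$ has Haar measure at least $1/2$, because $\int P=K$. On
this set $R\leq2K^2$, so its measure under $\pi$ is at most
$2K^3/T\leq2\epsilon$. Therefore $\|\pi-1\|\geq1-4\epsilon$.

Thus either $\epsilon>1/8$ or $1728\,\epsilon^{1/6}\geq1/2$. In both cases
$\epsilon\geq3456^{-6}$, and so
$K\geq3456^{-3/2}n^{1/4}\geq2\cdot10^{-6}|B|^{1/4}$.
\end{proof}

\section{The structure of $K$-positive sets}\label{struct-sec}

We now prove Theorem \ref{structure}. Recall that $\eta=\epsilon^{1/18}$. We may
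assume that $\eta$ is smaller than a suitable absolute constant, since otherwise
the theorem holds with $k=0$ for $C$ large enough.

\subsection{Decomposition of the spectral measure}

\begin{lemma}\label{classes}
There are finite subgroups $H_1,\ldots,H_k$ of $G$, with annihilators
$V_1,\ldots,V_k$, and pairwise disjoint measurable sets $\Omega_i\subset V_i$,
such that
\begin{enumerate}
\item[(a)] $P=(1+O(\eta))|H_i|$ on $\Omega_i$;
\item[(b)] $\lambda_{V_i}(\Omega_i)\geq1-\eta$;
\item[(c)] $\pi(\Omega_1\cup\ldots\cup\Omega_k)\geq1-O(\eta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\theta=X_0$, $\alpha=X_1$ and $\beta=X_0-X_1$. For $\xi\in\Omega$, let
$h(\xi)$ be the index of $V_\xi$ in $\widehat G$. Each of the following three
events has probability $1-O(\eta^2)$.

\smallskip
(i) $V_\theta=V_\alpha=V_\beta$. Indeed, if $V\not\subset W$ are open subgroups,
then $\lambda_V(W)\leq1/2$. So distinct open subgroups satisfy
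$\|\lambda_V-\lambda_W\|\geq1$. By (\ref{rows}) and Proposition \ref{near-haar},
$$
\P(V_\theta\neq V_\alpha)\leq
\E\big(\rho(\theta)+\|\mu_\theta-\mu_\alpha\|+\rho(\alpha)\big)=O(\eta^3).
$$
The pair $(\theta,\beta)$ has the same law as $(\theta,\alpha)$.

\smallskip
(ii) $\alpha\in V_\theta$, $\mu_\theta(\alpha)=(1+O(\eta))h(\theta)$ and
$\mu_\alpha(\theta)=(1+O(\eta))h(\alpha)$. Indeed, the set on which
$|\mu_\theta-\lambda_{V_\theta}|>\eta\mu_\theta$ has measure at most
$\rho(\theta)/\eta$ under $\mu_\theta$. This gives the first two statements, and
the third follows by exchanging $\theta$ and $\alpha$.

\smallskip
(iii) $P(\theta)/R(\theta)$ and $P(\alpha)/R(\alpha)$ lie in $[1-\eta,1]$.
Indeed, by (\ref{square}),
$$
\E\Big(1-\frac{P(\theta)}{R(\theta)}\Big)=\frac1T\int P(R-P)\leq\frac{K^3}n\leq\epsilon.
$$

Suppose that the three events occur. Then $\alpha\in V_\alpha$, and the identity
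$$
\mu_\theta(\alpha)\,\mu_\alpha(\theta)
=P(\beta)^2\,\frac{P(\theta)}{R(\theta)}\,\frac{P(\alpha)}{R(\alpha)}
$$
shows that $P(\beta)=(1+O(\eta))h(\beta)$. Both $\alpha$ and $\beta$ have law
$\pi$. Hence, for some absolute constant $C_1$, the set
$$
\Omega':=\big\{\xi\in\Omega\,:\,\xi\in V_\xi,\ |P(\xi)/h(\xi)-1|\leq C_1\eta\big\}
$$
satisfies $\pi(\Omega')\geq1-O(\eta^2)$.

For each open subgroup $V$, let $\Omega_V:=\{\xi\in\Omega':V_\xi=V\}$. These sets
are pairwise disjoint, and $\Omega_V\subset V$. By (i), we have
$\alpha\in\Omega_{V_\theta}$ with probability $1-O(\eta^2)$. Therefore
$$
\E\big(1-\lambda_{V_\theta}(\Omega_{V_\theta})\big)\leq
\E\big(1-\mu_\theta(\Omega_{V_\theta})\big)+\E\,\rho(\theta)=O(\eta^2).
$$
Let $V_1,\ldots,V_k$ be the open subgroups with $\lambda_V(\Omega_V)\geq1-\eta$,
and put $\Omega_i:=\Omega_{V_i}$ and $H_i:=V_i^\perp$. Properties (a) and (b)
hold by construction. By Markov's inequality, $V_\theta$ is one of the $V_i$ with
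probability $1-O(\eta)$. Together with the bound on $\pi(\Omega')$, this
gives (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
We use the subgroups of Lemma \ref{classes}, and we put
$$
N:=\sum_{i=1}^k\1_{H_i},\qquad w_i:=\int_{\Omega_i}P.
$$
By (a) and (b), $w_i=1+O(\eta)$. Since $\sum_iw_i\leq\int P=K$, we obtain
$k\leq(1+O(\eta))K$.

Next we bound $\sum_{x\in A}N(x)$ from below. By (c), (a) and (\ref{square}),
$$
(1-O(\eta))\,T\leq\sum_i\int_{\Omega_i}PR\leq(1+O(\eta))\sum_i|H_i|+K^3.
$$
Hence $\sum_i|H_i|\geq(1-O(\eta))n$. Moreover,
$$
|A\cap H_i|+K=\sum_{x\in H_i}p(x)=|H_i|\int_{V_i}P\geq w_i|H_i|.
$$
Summing over $i$, and using $kK=O(\epsilon n)$, we get
\begin{equation}\label{first}
\sum_{x\in A}N(x)\geq(1-O(\eta))\,n.
\end{equation}

Finally we control the overlaps between the subgroups. Let
$P_i:=P\1_{\Omega_i}$, and define
$$
u_i(x):=\int P_i(\xi)\,\overline{\langle x,\xi\rangle}\d\xi,\qquad
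g(\theta):=\sum_i\int P_i(\xi)P_i(\xi-\theta)\d\xi.
$$
The Fourier coefficients of $g$ are the numbers $\sum_i|u_i(x)|^2$. The sets
$\Omega_i$ are disjoint and $P$ is even, so $0\leq g\leq R$. Since
$\Omega_i\subset V_i$, we have $u_i(x)=w_i$ for every $x\in H_i$. Thus
$\sum_i|u_i(x)|^2\geq(1-O(\eta))N(x)$. By Parseval's identity and
(\ref{moments}),
\begin{equation}\label{second}
\sum_{x\in G}N(x)^2\leq(1+O(\eta))\int R^2\leq(1+O(\eta))\,n.
\end{equation}
From (\ref{first}) and (\ref{second}) we conclude that
$$
\sum_{x\in G}\big(\1_A(x)-N(x)\big)^2
=n-2\sum_{x\in A}N(x)+\sum_{x\in G}N(x)^2=O(\eta n).
$$
Each point of $A\,\triangle\,\bigcup_iH_i$ contributes at least $1$ to the left
side, which proves the last assertion of the theorem.
\end{proof}

\subsection{Some corollaries}

\begin{corollary}[Large subgroups]\label{subgroup}
There is an absolute constant $C'$ such that, if $A$ is $K$-positive and
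$|A|\geq C'K^4$, then some finite subgroup $H$ satisfies
$$
|H|\geq\frac{|A|}{2K}\qquad\text{and}\qquad|A\cap H|\geq\frac9{10}|H|.
$$
In particular, $K\geq(|A|/C')^{1/4}$ if $G$ is torsion-free, or if
$G=\Z/\ell\Z$ with $\ell$ prime and $|A|<9\ell/10$.
\end{corollary}

\begin{proof}
Choose $C'$ so that $C\eta\leq1/100$ in Theorem \ref{structure}. Since
$\1_A-\sum_i\1_{H_i}$ takes integer values, (\ref{close}) gives
$\sum_i|H_i|\geq0.99\,n$ and $\sum_i|H_i\setminus A|\leq0.01\,n$. So the
subgroups with $|H_i\setminus A|>|H_i|/10$ have total size at most $0.1\,n$. The
others have total size at least $0.89\,n$, and there are at most $1.01\,K$ of
them. The largest of them has the required properties. It is nontrivial because
$0\notin A$, and the last assertion follows.
\end{proof}

The generalized van der Corput inequality of \cite{BL} (Subsection 1.4) involves
a positive-definite family of weights $(a_h)$ with sum $1$. The smaller $a_0$ is,
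the stronger the inequality. Our results limit what equal weights can achieve.

\begin{corollary}[Equal weights]
Let $D\subset\Z^d\setminus\{0\}$ be finite, nonempty and symmetric. Let $(a_h)$
be a real positive-definite family with sum $1$, which is constant on $D$ and
vanishes outside $D\cup\{0\}$. Then $a_0\geq c\,|D|^{-3/4}$, where $c>0$ is
absolute.
\end{corollary}

\begin{proof}
Let $a$ be the value on $D$. If $a\leq0$, then $a_0\geq1$. Otherwise $D$ is
$K$-positive with $K=a_0/a$, and $a_0=K/(K+|D|)$. We conclude by
Corollary \ref{subgroup}.
\end{proof}

\subsection{Questions}

\begin{question}
The sets in the Appendix lie in groups of exponent $4$. Can the threshold $K^4$
be lowered for groups without elements of order $2$? A lower power of $K$ would
improve the exponent in Theorem \ref{cosine}.
\end{question}

\begin{question}
For finite $G$, the values of $\widehat{\1_A}$ are the eigenvalues of the Cayley
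graph of $A$, and cosets of subgroups contained in $A\cup\{0\}$ are cliques. Is
there an analogue of Theorem \ref{structure} for all regular graphs whose least
eigenvalue is at least $-K$ and whose degree is much larger than $K^4$?
\end{question}

\section{Appendix. A remark on the threshold $K^4$}

\begin{claim*}
For arbitrarily large $K$, there is a $K$-positive set $A$ in a finite abelian
group $G$ with the following properties: $|A|\geq K^4$ and, for all subgroups
$H_1,\ldots,H_k$ of $G$ with $k\leq K^2/60$,
$$
\sum_{x\in G}\Big(\1_A(x)-\sum_{i=1}^k\1_{H_i}(x)\Big)^2\geq\frac{|A|}2.
$$
\end{claim*}

The construction uses the relative difference set which underlies the Kerdock
codes (\cite{HK}). It is a Cayley graph version of de Caen's equiangular lines
(\cite{dC}), which serve in \cite{JMTZ} to show that the exponent $1/4$ is
optimal for dense graphs.

\begin{proof}[Proof of the Claim]
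Let $r\geq8$ be a power of $2$, and let $\F$ be the field with $2r^2$ elements.
The law
$$
(x,y)\oplus(x',y'):=(x+x',\,y+y'+xx')
$$
makes $\Lambda:=\F\times\F$ an abelian group of order $4r^4$ and exponent $4$.
Let $S:=\F\times\{0\}$ and $\Lambda_0:=\{0\}\times\F$. We have
$$
(x,0)\ominus(x',0)=\big(x+x',\,x'(x+x')\big).
$$
So the differences of distinct elements of $S$ cover $\Lambda\setminus\Lambda_0$
exactly once, and they avoid the subgroup $\Lambda_0$.

Let $G$ be the dual of $\Lambda$, and let $H:=\Lambda_0^\perp$, so that
$|H|=2r^2$. For $g\in G$, put $\sigma(g):=\sum_{s\in S}g(s)$. By the property of
the differences of $S$,
$$
|\sigma(g)|^2=2r^2+4r^4\,\1_{\{0\}}(g)-2r^2\,\1_H(g).
$$
Thus $\sigma$ vanishes on $H\setminus\{0\}$. Outside $H$, $\sigma(g)$ is a
Gaussian integer of norm $2r^2$. As $r$ is a power of $2$, the only such integers
are $\pm r\pm ir$. It follows that the even positive-definite function
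$$
p:=\frac12\Big(1+\1_H+\frac{\operatorname{Re}\sigma}r\Big)
$$
takes only the values $0$ and $1$ on $G\setminus\{0\}$, and that $p(0)=r+1$. So
$A:=\{g\neq0:p(g)=1\}$ is $K$-positive with $K=r+1$.

For every subgroup $M$ of $G$ we have
\begin{equation}\label{sum-M}
|A\cap M|+K=\sum_{g\in M}p(g)
=\frac12\Big(|M|+|M\cap H|+\frac{|M|\,|S\cap M^\perp|}r\Big).
\end{equation}
Taking $M=G$, we find that $|A|=2r^4+2r^3+r^2-r-1\geq2r^4\geq K^4$.

For a general $M$, let $t:=|S\cap M^\perp|$. The nonzero differences of $S$ are
distinct, so $t(t-1)\leq|M^\perp|=4r^4/|M|$. Hence $t\leq1+2r^2|M|^{-1/2}$, and
(\ref{sum-M}) gives
$$
|A\cap M|\leq\frac{|M|}2+r^2+\frac{|M|}{2r}+r\sqrt{|M|}\leq\frac58|M|+5r^2.
$$
Equivalently, $3|A\cap M|\leq5|M\setminus A|+40r^2$.

Now let $H_1,\ldots,H_k$ be subgroups, and let $\Sigma$ be the sum in the Claim.
Put $u:=\sum_i|A\cap H_i|$ and $v:=\sum_i|H_i\setminus A|$. Then
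$3u\leq5v+40r^2k$. Since $\1_A-\sum_i\1_{H_i}$ takes integer values, we also have
$\Sigma\geq\big||A|-u\big|+v$. Therefore
$$
3|A|\leq5\Sigma+40r^2k.
$$
If $k\leq K^2/60$, then $k\leq r^2/40$, so $40r^2k\leq r^4\leq|A|/2$. This gives
$\Sigma\geq|A|/2$.
\end{proof}

\end{document}
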